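\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\set}[1]{\{#1\}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\ok}{\mathit{ok}}
\newcommand{\Fair}{\mathsf{AssumeFair}}
\newcommand{\st}[3]{\langle #1,#2,#3\rangle}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\eps}{\varepsilon}
\newcommand{\runin}[1]{\smallskip\noindent{\bf #1}}

\title{The Approximability of Minimum Environment Assumptions for Synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
An unrealizable specification can often be repaired by assuming that the
environment treats some edges of the synthesis game fairly. Chatterjee,
Henzinger, and Jobstmann proved that finding a smallest such set of edges is
NP-hard, and computed a locally minimal one instead. We determine how well
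the smallest set can be approximated. For every $0<\eps<1/2$, it is NP-hard to
tell whether a game with $n$ states needs at most $n^{\eps}$ or at least
$n^{1-\eps}$ fair edges, already for reachability objectives. The exponent is
optimal, because every locally minimal set is within a factor~$n$ of the
minimum. In terms of the number $r$ of environment states that lie on cycles,
we locate the threshold up to constant factors. For B\"uchi objectives, ratio
$O(r/\log r)$ is achievable in polynomial time, and ratio $o(r/\log r)$ is not,
unless satisfiability of general Boolean circuits can be decided in
subexponential time. The lower bounds rest on a result of independent interest:
the minimum weight of a satisfying assignment of a monotone circuit of size $n$
is NP-hard to approximate within $n^{1-\eps}$. To our knowledge, NP-hardness was
not known for any polynomial factor.
\end{abstract}

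\section{Introduction}

Reactive synthesis builds a system from its specification by solving a game
between the system and its environment. When the system loses this game, the
cause is often a property of the environment that the designer took for
granted and did not write down. A synthesis tool should then propose the
missing assumption. Since the designer has to read the proposal and check it
against the real environment, it should be short.

Chatterjee, Henzinger, and Jobstmann~\cite{CHJ08} compute such assumptions on
the game graph. They first forbid the environment edges after which the
specification can no longer be satisfied, and then declare some other
environment edges to be \emph{fair}. The first step has a canonical solution
that is easy to compute. For the second step, they prove that minimizing the
number of fair edges is NP-hard, and they give a procedure that removes edges
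until no further edge can be spared. This leaves open whether an efficient
algorithm can come close to the minimum. We show that none can, and we
determine how far from the minimum it must stay.

\runin{Example.}
A client has to obtain one answer. It can ask a central server $v_0$, or it can
ask a dispatcher, in which case the environment forwards the request to one of
the replicas $v_1,\dots,v_k$. Each $v_i$ is an environment state with a
self-loop, which models stalling, and an edge $e_i$ to the goal. Without an
assumption the client loses. It wins if $e_0$ is fair, and it also wins if all
of $e_1,\dots,e_k$ are fair. Both assumptions are locally minimal, so a
procedure that happens to remove $e_0$ first returns $k$ edges where one would
do. The sufficient assumptions are described by the monotone formula
$e_0\vee(e_1\wedge\dots\wedge e_k)$. Here the better solution is easy to see.
We will construct games in which a gap of almost the same order cannot be
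detected efficiently.

\runin{Contributions.}
Let $n$ be the number of states of the game, and let $r\le n$ be the number of
environment states that lie on a cycle. We prove the following.
\begin{enumerate}
\item For every $0<\eps<1/2$, it is NP-hard to distinguish games that need at
most $n^{\eps}$ fair edges from games that need at least $n^{1-\eps}$. Unless NP
has algorithms with running time $2^{m^\delta}$ for all $\delta>0$, even the
ratio $n/2^{c(\log\log n)^2}$ is out of reach for some constant $c$
(Theorem~\ref{thm:main}).
\item Every locally minimal assumption has at most $r$ edges. For B\"uchi and
co-B\"uchi objectives and every constant $c$, the ratio
$\lceil r/(c\log r)\rceil$ is achievable in time $r^c\cdot n^{O(1)}$
(Theorem~\ref{thm:upper}).
\item The exponent of this running time can be made independent of $c$ \emph{if
and only if} satisfiability of Boolean circuits is subexponential
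(Theorem~\ref{thm:threshold}). The latter is a form of the collapse
$\mathrm{FPT}=\mathrm{W[P]}$. Barring it, the best polynomial-time ratio is
$\Theta(r/\log r)$.
\end{enumerate}
The lower bounds hold for reachability objectives on synthesis games with one
input signal and one output signal, in which no safety assumption is needed.

We obtain them from monotone circuits. We show that the minimum weight of a
satisfying assignment of a monotone circuit of size $n$ is NP-hard to
approximate within $n^{1-\eps}$. The main step is a small \emph{monotone} circuit
that recovers all witnesses encoded in a sparse set of inputs. The proof does
not use probabilistically checkable proofs (PCPs).

\runin{Related works.}
Work on assumptions after~\cite{CHJ08} has mostly pursued other criteria.
Brenguier~\cite{Bre16} studies assumptions that are weakest as languages. Anand
et al.~\cite{AMNS23} give up minimality and compute permissive assumptions for
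parity games in polynomial time. Banerjee et al.~\cite{BMMSS23} solve games
whose fair edges are given. We are not aware of earlier results on
approximating the minimum number of fair edges.

The minimum monotone satisfying assignment problem goes back to Alekhnovich et
al.~\cite{ABMP01}. Dinur and Safra~\cite{DS04} proved that it is NP-hard to
approximate within $2^{\log^{1-o(1)}n}$, already in depth three. Later PCPs
sharpen the $o(1)$ term~\cite{DHK15,Hir22} but do not give a polynomial factor;
see~\cite{GLRZ26} for a recent account. Charikar et al.~\cite{CNW16} obtained
the factor $n^{1/3-\eps}$ under an average-case conjecture on planted dense
subgraphs. Chlamt\'a\v{c} et al.~\cite{CMV23} give algorithms with ratio
$n^{1-\delta}$ for every fixed depth, and sketch integrality gaps that approach
$n$ as the depth grows. Our circuits have unbounded depth.

Two earlier reductions are closest to ours. Umans~\cite{Uma99} used dispersers
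to prove polynomial-factor hardness for circuits that compute a monotone
function but \emph{may contain negations}. The idea of encoding a witness by its
neighborhood in a disperser is his. Negations, however, have no counterpart in
our games. Marx~\cite{Mar13} creates a gap within monotone circuits by taking a
conjunction over a perfect family of hash functions, and we borrow this idea as
well. His circuit grows exponentially with the weight of the solution, so it
yields parameterized hardness. It is refined in~\cite{GLRZ26}, and combined with
list-recoverable codes in~\cite{LZ26}. Our new step is to hash candidate
witnesses instead of input variables, and to grow these candidates prefix by
prefix in monotone hash tables. This keeps the circuit polynomial. Prefix search
itself is familiar from learning theory~\cite{KM93}, and gap amplification by
composition appears in~\cite{ABMP01}. Our upper bound uses the partitioning
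method of Halld\'orsson~\cite{Hal00}.

\runin{Outline.}
Section~\ref{sec:prelim} fixes notation and states the results that we cite.
Section~\ref{sec:games} translates monotone circuits into synthesis games.
Section~\ref{sec:circuits} constructs the hard circuits, and
Section~\ref{sec:upper} gives the approximation algorithm.
Section~\ref{sec:combining} derives the main theorems.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are to base 2, and $[N]=\set{1,\dots,N}$.

\runin{Games and Objectives.}
A \emph{game graph} $G=((S,E),(S_1,S_2))$ is a finite directed graph in which
every state has a successor, with a partition of the states between player~1
(the system) and player~2 (the environment). The owner of the current state
chooses the next one. We write $E_2$ for the set of edges that leave $S_2$, and
$\Inf(\pi)$ for the set of states that a play $\pi$ visits infinitely often. A
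\emph{parity objective} $\Phi$ assigns a natural number, the priority, to every
state, and consists of the plays $\pi$ for which the least priority in
$\Inf(\pi)$ is even. \emph{B\"uchi} and \emph{co-B\"uchi} objectives use the
priorities $\set{0,1}$ and $\set{1,2}$, respectively. A \emph{reachability}
objective asks for a visit to a set of target states. Our target sets are closed
under successors, so reachability is a special case of both B\"uchi and
co-B\"uchi. A strategy is \emph{memoryless} if its choices depend only on the
current state.

An \emph{instance} consists of $G$, an initial state $s_I$, and an objective
$\Phi$. We call a player-2 state \emph{cyclic} if it lies on a cycle of $G$.
Throughout, $n=|S|$, and $r$ is the number of cyclic states. An instance is a
\emph{synthesis game} with one input and one output signal if the players
alternate, $s_I\in S_1$, every state is labeled by a bit, and every state has
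exactly one successor with each label.

\runin{Fair Assumptions.}
Let $E_l\subseteq E_2$. A play is \emph{fair} for $E_l$ if it takes infinitely
often every edge $(s,t)\in E_l$ whose source it visits infinitely
often.\footnote{The formula in~\cite{CHJ08} asks only that $t$ be visited
infinitely often. Our proofs are valid for both readings, and the proof of
Lemma~\ref{lem:prune} shows that they give the same sufficient sets.}
The objective $\Fair(E_l,\Phi)$ consists of the plays that are unfair for $E_l$
or belong to $\Phi$. The set $E_l$ is \emph{sufficient} if player~1 wins this
objective from $s_I$. Supersets of sufficient sets are sufficient. A sufficient
set is \emph{locally minimal} if no proper subset is sufficient.

We consider only instances in which $E_2$ is sufficient, and write $\opt(G)$ for
the least size of a sufficient set. An algorithm has \emph{ratio} $\rho$ if it
always returns a sufficient set with at most $\rho\cdot\opt(G)$ edges.

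\begin{theorem}[Fair games~\cite{Kla94,CHJ08}]\label{thm:fair}
(i)~If $\Phi$ is a parity objective and $E_l$ is sufficient, then player~1 has a
memoryless winning strategy from $s_I$ for $\Fair(E_l,\Phi)$, since this is a
Rabin objective. (ii)~Sufficiency can be tested in polynomial time for B\"uchi
and co-B\"uchi objectives.
\end{theorem}

\runin{Circuits.}
A \emph{Boolean circuit} $f$ has input nodes, binary gates $\wedge$ and $\vee$,
and negations. Its size $|f|$ is the number of nodes, including the inputs.
Larger conjunctions and disjunctions abbreviate trees of binary gates. A
\emph{monotone circuit} has neither negations nor constants. For a monotone
circuit $C$ with inputs $x_1,\dots,x_N$, we identify an assignment with the set
$X\subseteq[N]$ of its true inputs, and write $\opt(C)$ for the least size of an
accepted set. Such a circuit accepts $[N]$ and rejects~$\emptyset$.

For $u\in\set{0,1}^m$, the \emph{dual-rail code} $\widehat u\in\set{0,1}^{2m}$
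has one entry for each $i\in[m]$ and $b\in\set{0,1}$, which is 1 iff $u_i=b$. A
Boolean circuit $P$ with $m$ inputs can be turned into a monotone circuit $P^+$
of size $O(|P|)$ with $2m$ inputs: compute every node together with its negation,
using De Morgan's laws. For all $u\in\set{0,1}^m$ and $z\in\set{0,1}^{2m}$,
\begin{equation}\label{eq:rail}
P^+(\widehat u)=P(u),\qquad P^+(\mathbf 0)=0,\qquad
z\ge\widehat u\ \Rightarrow\ P^+(z)\ge P(u).
\end{equation}

\runin{Dispersers.}
For a function $\Gamma:\set{0,1}^m\times[D]\to[N]$, let
$\Gamma(u)=\set{\Gamma(u,y)\mid y\in[D]}$. We call $\Gamma$ a
\emph{$K$-disperser} if for every $X\subseteq[N]$ with $|X|<N/2$, fewer than $K$
words $u$ satisfy $\Gamma(u)\subseteq X$. We call $\Gamma$ a
\emph{$\kappa$-extractor} if $\Gamma(u,y)$ is within total variation distance
$1/4$ of uniform whenever $u$ takes no value with probability above
$2^{-\kappa}$, and $y$ is uniform and independent of $u$.

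A $\kappa$-extractor is a $\lceil 2^\kappa\rceil$-disperser. Otherwise we could
draw $u$ uniformly from the words with $\Gamma(u)\subseteq X$, and the output
would always lie in a set of density below $1/2$. We use two known
constructions, with their outputs truncated to the stated lengths.

\begin{theorem}[Extractors~\cite{GUV09,Zuc07}]\label{thm:ext}
\begin{enumerate}
\item[(i)] For all integers $m,\ell$ with $1\le\ell\le m/2$, there is a
$2\ell$-extractor with $N=2^\ell$ and $D=m^{O(1)}$ that is computable in time
$m^{O(1)}$. The constants are absolute~\cite{GUV09}.
\item[(ii)] For every $0<\delta<1$, there are a constant $c_\delta$ and a
polynomial-time computable family of $\delta m$-extractors with
$N=2^{\lfloor\delta m/2\rfloor}$ and $D\le c_\delta m$, for all large
$m$~\cite{Zuc07}.
\end{enumerate}
\end{theorem}

\section{Assumptions and Monotone Circuits}
\label{sec:games}

We first generalize the example from the introduction to arbitrary monotone
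circuits. Player~1 resolves the disjunctions, player~2 resolves the
conjunctions, and every input is a loop in which player~2 can stall.

\runin{Reduction.}
Let $C$ be a monotone circuit with $N$ inputs and output node $o$. Add a new node
$\top$. For every node $g$ and bit $b$, the game $G_C$ has a player-1 state
$\st g1b$ and a player-2 state $\st g2b$, both labeled by $b$. The edges are as
follows.
\[
\begin{array}{l@{\qquad}l@{\qquad}l}
\text{node } g & \text{successors of }\st g1b & \text{successors of }\st g2b\\
\hline
g_0\vee g_1   & \st{g_0}20,\ \st{g_1}21 & \st g10,\ \st g11\\
g_0\wedge g_1 & \st g20,\ \st g21       & \st{g_0}10,\ \st{g_1}11\\
\text{input}  & \st g20,\ \st g21       & \st g10,\ \st\top11\\
\top          & \st\top20,\ \st\top21   & \st\top10,\ \st\top11
\end{array}
\]
The initial state is $\st o10$, and the objective is to reach one of the four
states of $\top$. This is a synthesis game with one input and one output signal.
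The target is reachable from every state, so the safety assumption
of~\cite{CHJ08} is empty.

\begin{theorem}\label{thm:game}
The game $G_C$ has $n=4|C|+4$ states, of which $r=2N+2$ are cyclic, and
$\opt(G_C)=\opt(C)$.
\end{theorem}
\begin{proof}
A play spends at most two steps at a gate and then moves to a child. The child
is chosen by player~1 at a disjunction and by player~2 at a conjunction. Hence
every play from the initial state arrives at an input, and the cyclic states are
the player-2 states of the inputs and of $\top$.

Suppose that $C$ accepts $X$. Let $E_l$ consist of the edges
$(\st{x_v}20,\st\top11)$ with $v\in X$. Player~1 can keep the play on nodes that
are true under $X$, so it arrives at an input $x_v$ with $v\in X$. There she
always moves to $\st{x_v}20$. If the play never reaches the target, it visits
$\st{x_v}20$ infinitely often and never visits $\st\top11$, so it is unfair. Thus
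$E_l$ is sufficient, and $|E_l|=|X|$.

Conversely, let $E_l$ be sufficient. Let $X$ be the set of all $v$ such that
$E_l$ contains an edge from a state of $x_v$ to $\st\top11$. Then
$|X|\le|E_l|$. Suppose that $C$ rejects $X$. Player~2 can keep the play on false
nodes until it arrives at an input $x_v$ with $v\notin X$, and then always move to
$\st{x_v}10$. Only player-2 states of $x_v$ are visited infinitely often. An edge
of $E_l$ that leaves such a state leads to $\st{x_v}10$ and is taken at every
visit. So the play is fair and misses the target, a contradiction.
\qed
\end{proof}

\section{Hard Monotone Circuits}
\label{sec:circuits}

We now reduce the satisfiability of a Boolean circuit $f$ to a gap problem for
monotone circuits. We first obtain a gap that is almost linear in the number of
inputs, and then one that is almost linear in the size.

\subsection{Decoding without Negations}

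Let $f$ have $m$ inputs, let $\Gamma:\set{0,1}^m\times[D]\to[N]$ be a
$K$-disperser given by a Boolean circuit, and let $1\le k\le m$. Split the $m$
positions into $k$ nonempty blocks of at most $\lceil m/k\rceil$ positions. We
write $u[j{\leftarrow}\beta]$ for the word $u$ with block $j$ overwritten by
$\beta$, and $w^{(j)}$ for the word $w$ with the blocks $j+1,\dots,k$ set to zero.
Thus $w^{(0)}=0^m$ and $w^{(k)}=w$. We encode $w$ by the set
\[
\Enc(w)=\Gamma(w^{(1)})\cup\dots\cup\Gamma(w^{(k)})\subseteq[N],
\]
which is nonempty and has at most $kD$ elements.

Our circuit will decide, for $|X|<N/2$, whether $X$ contains the encoding of a
satisfying assignment of $f$. At every length, fewer than $K$ prefixes are
consistent with $X$. The circuit stores them in a hash table in dual-rail code,
which allows it to compute any function of a stored word without negations. A
collision superimposes two codes. By monotonicity, this can turn rejection into
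acceptance, but never the reverse. We therefore run the computation for a whole
family of hash functions, one of which has no collision, and take the
conjunction.

\runin{Hash functions.}
Let $q$ be a prime with $mK^2<q\le 2mK^2$. For $\xi\in\Fq$, define
$h_\xi(u)=\sum_{i=1}^m u_i\xi^{i-1}\in\Fq$. Two distinct words have the same hash
value for fewer than $m$ values of $\xi$. Hence for every set of at most $K$
words, some $h_\xi$ is injective on that set.

\runin{Construction.}
We allow the constants 0 and 1 for now, and remove them later. For every
$\xi\in\Fq$ we build tables $T^\xi_0,\dots,T^\xi_k$. A table has one \emph{cell}
for each $c\in\Fq$. A cell is a vector of $2m$ nodes, indexed like a dual-rail
code.
\begin{enumerate}
\item \emph{Initial table.} The cell $T^\xi_0[0]$ is the constant
$\widehat{0^m}$. All other cells of $T^\xi_0$ are the constant $\mathbf 0$.

\item \emph{Candidates.} Let $1\le j\le k$, let $c\in\Fq$, and let $\beta$ be a
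value for block $j$. For a predicate $P$ on words, let $Q$ be a Boolean circuit
for $u\mapsto P(u[j{\leftarrow}\beta])$, and put
\[
[\![P]\!]_{c,\beta}=Q^+\big(T^\xi_{j-1}[c]\big).
\]
We suppress $\xi$ and $j$ in this notation, and call the argument of $P$
always~$u'$.

\item \emph{Filter.} A candidate passes if its disperser neighbors are all
present:
\[
\ok_{c,\beta}=\bigwedge_{y\in[D]}\ \bigvee_{v\in[N]}
\Big(x_v\wedge[\![\,\Gamma(u',y)=v\,]\!]_{c,\beta}\Big).
\]

\item \emph{Next table.} For $c'\in\Fq$, $i\in[m]$, and $b\in\set{0,1}$, let
\[
T^\xi_j[c']_{i,b}=\bigvee_{c,\beta}
\Big(\ok_{c,\beta}\wedge
[\![\,h_\xi(u')=c'\text{ and }u'_i=b\,]\!]_{c,\beta}\Big).
\]

\item \emph{Output.} The output is
$C'=\bigwedge_{\xi\in\Fq}\bigvee_{c\in\Fq}f^+\big(T^\xi_k[c]\big)$.
\end{enumerate}
There are at most $q^2k\,2^{\lceil m/k\rceil}$ choices of $(\xi,j,c,\beta)$. Each
involves $DN+2mq$ predicates, whose circuits have size polynomial in $|\Gamma|$,
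$m$, and $\log q$. The output uses $q^2$ copies of $f^+$. So $C'$ can be
constructed in time polynomial in $|f|$, $|\Gamma|$, $D$, $N$, $K$, and
$2^{m/k}$.

\begin{lemma}\label{lem:complete}
If $f(w)=1$ and $\Enc(w)\subseteq X$, then $C'$ accepts $X$.
\end{lemma}
\begin{proof}
Fix any $\xi$. We show by induction on $j$ that, on input $X$,
\[
T^\xi_j[h_\xi(w^{(j)})]\ \ge\ \widehat{w^{(j)}}.
\]
This holds for $j=0$, since $h_\xi(0^m)=0$. For $j\ge1$, let
$c=h_\xi(w^{(j-1)})$ and let $\beta$ be block $j$ of $w$, so that
$w^{(j-1)}[j{\leftarrow}\beta]=w^{(j)}$. By the induction hypothesis
and~\eqref{eq:rail}, we have $[\![P]\!]_{c,\beta}=1$ for every predicate $P$ that
holds for $w^{(j)}$. Since $\Gamma(w^{(j)})\subseteq X$, this gives
$\ok_{c,\beta}=1$. The term $(c,\beta)$ in Step~4 then sets all required entries
of $T^\xi_j[h_\xi(w^{(j)})]$ to~1.

For $j=k$, we obtain $f^+(T^\xi_k[h_\xi(w)])=1$ from~\eqref{eq:rail}. As $\xi$ was
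arbitrary, $C'$ accepts.
\qed
\end{proof}

\begin{lemma}\label{lem:sound}
If $|X|<N/2$ and $C'$ accepts $X$, then $X\neq\emptyset$ and $f$ is satisfiable.
\end{lemma}
\begin{proof}
Let $L=\set{u\mid\Gamma(u)\subseteq X}$. Since $\Gamma$ is a $K$-disperser,
$|L|<K$. Fix $\xi$ such that $h_\xi$ is injective on $L$. Define
$U_0=\set{0^m}$ and, for $1\le j\le k$,
\[
U_j=\set{u[j{\leftarrow}\beta]\mid u\in U_{j-1},\ \beta\text{ a value for block }j}\cap L.
\]
Then $h_\xi$ is injective on each $U_j$. We claim that, on input $X$,
\begin{equation}\label{eq:exact}
T^\xi_j[c]=
\begin{cases}
\widehat u & \text{if }u\in U_j\text{ and }h_\xi(u)=c,\\
\mathbf 0  & \text{if there is no such }u.
\end{cases}
\end{equation}
For $j=0$ this is the definition. Assume it for $j-1$, and consider a pair
$(c,\beta)$. If $T^\xi_{j-1}[c]=\mathbf 0$, then all nodes $[\![P]\!]_{c,\beta}$
are 0 by~\eqref{eq:rail}, and the pair contributes nothing in Step~4. Otherwise
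$T^\xi_{j-1}[c]=\widehat u$ for some $u\in U_{j-1}$. Put
$u'=u[j{\leftarrow}\beta]$. By~\eqref{eq:rail},
$[\![P]\!]_{c,\beta}=P(u')$ for every $P$. In particular, $\ok_{c,\beta}=1$ iff
$u'\in L$. In that case the pair contributes $\widehat{u'}$ to the cell
$h_\xi(u')$ and nothing to the other cells.

Every word of $U_{j-1}$ occupies a cell. Hence $T^\xi_j[c']$ is the entrywise
disjunction of the codes $\widehat{u'}$ with $u'\in U_j$ and $h_\xi(u')=c'$. There
is at most one such $u'$, which proves~\eqref{eq:exact}.

Since $C'$ accepts, $f^+(T^\xi_k[c])=1$ for our $\xi$ and some $c$. By
\eqref{eq:rail} and~\eqref{eq:exact}, this cell equals $\widehat w$ for some
$w\in U_k$ with $f(w)=1$. Finally, $w\in L$ implies $X\ne\emptyset$.
\qed
\end{proof}

Let $C=C'\vee(x_1\wedge\dots\wedge x_N)$. This circuit accepts $[N]$, and by
Lemma~\ref{lem:sound} it rejects $\emptyset$. Propagating the constants therefore
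leaves a monotone circuit, in which we keep all $N$ input nodes. The two lemmas
give the following theorem.

\begin{theorem}\label{thm:gap}
Given a Boolean circuit $f$ with $m$ inputs, a circuit for a $K$-disperser
$\Gamma:\set{0,1}^m\times[D]\to[N]$, and $k\in[m]$, we can construct a monotone
circuit $C$ with $N$ inputs such that $\opt(C)\le kD$ if $f$ is satisfiable, and
$\opt(C)\ge N/2$ otherwise. The construction takes time polynomial in $|f|$,
$|\Gamma|$, $D$, $N$, $K$, and $2^{m/k}$.
\end{theorem}

\subsection{From Inputs to Size}

The circuit of Theorem~\ref{thm:gap} is polynomially larger than its number of
inputs. We remove almost all of this overhead by composition. For monotone
circuits $A$ and $B$ with $N_A$ and $N_B$ inputs, let $A\circ B$ be obtained by
replacing each input of $A$ with a separate copy of $B$. It has $N_AN_B$ inputs,
and
\begin{equation}\label{eq:compose}
|A\circ B|\le|A|+N_A|B|,\qquad \opt(A\circ B)=\opt(A)\cdot\opt(B).
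\end{equation}
The equality holds because the copies have disjoint inputs, and a set is
accepted iff the copies that accept their parts form a set accepted by $A$. The
outer circuit occurs only once, so its overhead is harmless as long as it is
smaller than the rest. We therefore use large circuits near the output and
smaller ones near the inputs.

\begin{theorem}\label{thm:size}
There is a constant $c_1$ with the following property. Let $f$ be a Boolean
circuit with $m\ge4$ inputs and size at most $2m$. Let $\ell$ be an integer with
$\log m\le\ell\le m/2$, and put
\[
\Lambda=\log(2\ell/\log m),\qquad \Delta=m^{c_1\Lambda}.
\]
In time $2^{O(\ell)}$ we can construct a monotone circuit $C$ with
$|C|\ge2^\ell$ such that $\opt(C)\le\Delta$ if $f$ is satisfiable, and
$\opt(C)\ge 8|C|/\Delta$ otherwise.
\end{theorem}
\begin{proof}
Let $\ell_0=\lceil\log m\rceil$. For an integer $i$ with $\ell_0\le i\le m/2$,
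apply Theorem~\ref{thm:gap} with $k=m$ and the extractor of
Theorem~\ref{thm:ext}(i), where $N=2^i$ and $K=2^{2i}$. As $m\le2^i$, this takes
time $2^{O(i)}$. Hence, for an absolute integer constant $\gamma\ge2$, we obtain a
monotone circuit $B_i$ with $2^i$ inputs and size at most $2^{\gamma i}$. It has
$\opt(B_i)\le m^\gamma$ if $f$ is satisfiable, and $\opt(B_i)\ge2^{i-1}$
otherwise.

Define circuits $C_i$ with $2^i$ inputs by
\[
C_i=
\begin{cases}
B_i & \text{if }\ell_0\le i<\gamma\ell_0,\\
B_\lambda\circ C_{i-\lambda}\ \text{ with }\lambda=\lfloor i/\gamma\rfloor
& \text{if }i\ge\gamma\ell_0.
\end{cases}
\]
In the second case $\ell_0\le\lambda\le i/2$, so both factors are defined. Let
$C=C_\ell$, and let $\tau\le\ell$ be the number of circuits $B_i$ of which it is
the composition. Since $\lambda\ge i/(2\gamma)$, we have
$\ell_0\le\ell\,(1-1/(2\gamma))^{\tau-1}$. Therefore
\[
\tau\le1+2\gamma\ln(\ell/\ell_0)\le2\gamma\Lambda .
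\]

In a recursive step, $|B_\lambda|\le2^{\gamma\lambda}\le2^i$. So
\eqref{eq:compose} gives
\[
|C_i|/2^i\le1+|C_{i-\lambda}|/2^{i-\lambda}.
\]
In the base case, $|C_i|\le2^{\gamma^2\ell_0}\le(2m)^{\gamma^2}$. It follows that
$|C|\le2^\ell\big(m+(2m)^{\gamma^2}\big)$, and $C$ can be built in time
$2^{O(\ell)}$.

If $f$ is satisfiable, then
$\opt(C)\le m^{\gamma\tau}\le m^{2\gamma^2\Lambda}$ by~\eqref{eq:compose}.
Otherwise $\opt(C)\ge2^{\ell-\tau}$, and so
\[
8|C|/\opt(C)\le8\cdot2^{2\gamma\Lambda}\big(m+(2m)^{\gamma^2}\big).
\]
Since $\Lambda\ge1$, both bounds are at most $m^{c_1\Lambda}$ for a suitable
constant $c_1$.
\qed
\end{proof}

\section{Computing Small Assumptions}
\label{sec:upper}

\subsection{Locally Minimal Assumptions}

A game may have quadratically many player-2 edges, but one fair edge per state
is always enough. The proof follows the usual decomposition of a graph into end
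components.

\begin{lemma}\label{lem:prune}
Let $\Phi$ be a parity objective. Every locally minimal sufficient set contains
at most one edge from each cyclic state, and no other edges.
\end{lemma}
\begin{proof}
Let $E_l$ be sufficient. We find a sufficient subset $E'$ of the stated form,
which proves the lemma. By Theorem~\ref{thm:fair}, player~1 has a memoryless
winning strategy $\alpha$ for $\Fair(E_l,\Phi)$. Let $H$ be obtained from $G$ by
keeping only the edge chosen by $\alpha$ at each player-1 state, and then only the
states reachable from $s_I$.

We delete states from $H$ one at a time, starting with $E'=\emptyset$. As long as
the remaining graph has a cycle, choose a strongly connected component $Z$ of it
that contains a cycle.
\begin{enumerate}
\item[(a)] If some $(s,t)\in E_l$ has $s\in Z$ and $t\notin Z$, add one such edge
to $E'$ and delete its source $s$.
\item[(b)] Otherwise, delete a state of least priority in $Z$.
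\end{enumerate}
In case~(b) this priority is even. Indeed, some play consistent with $\alpha$
moves to $Z$, stays there, and takes every edge of $H$ inside $Z$ infinitely
often. This play is fair for $E_l$, so it belongs to $\Phi$.

Every edge of $E'$ leaves a cyclic state, and no state contributes twice. Let
$\pi$ be a play from $s_I$ consistent with $\alpha$. The set $\Inf(\pi)$ is
strongly connected in $H$ and contains a cycle, so one of its states is deleted.
Let $s$ be the first one, and let $Z$ be the component chosen at that moment.
Then $\Inf(\pi)\subseteq Z$. In case~(a), the set $E'$ contains an edge $(s,t)$
with $t\notin\Inf(\pi)$, so $\pi$ is unfair for $E'$. In case~(b), the state $s$
has the least priority in $\Inf(\pi)$, so $\pi\in\Phi$. Hence $\alpha$ wins
$\Fair(E',\Phi)$.
\qed
\end{proof}

If $\opt(G)=0$, then the empty set is the only locally minimal set. So the
procedure of~\cite{CHJ08} has ratio $r$, and is exact for $r\le1$. The example in
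the introduction has $r=k+1$ and shows that its ratio can be as bad as $r-1$. From
now on we assume $r\ge2$.

\subsection{Saving a Logarithmic Factor}

Let $1\le d\le r$. The procedure has three steps.
\begin{enumerate}
\item \emph{Partition.} Split the cyclic states into $d$ groups of at most
$\lceil r/d\rceil$ states. For $J\subseteq[d]$, let $E_J$ be the set of all edges
that leave a state in one of the groups indexed by $J$.
\item \emph{Search.} Find a set $J$ of least size such that $E_J$ is sufficient.
\item \emph{Shrink.} Go once through the edges of $E_J$, and remove each edge
whose removal leaves a sufficient set. Return the result.
\end{enumerate}
A minimum sufficient set is locally minimal. By Lemma~\ref{lem:prune}, its edges
leave cyclic states, so it is contained in some $E_J$ with $|J|\le\opt(G)$. Hence
Step~2 finds a set $J$ with $|J|\le\opt(G)$. The result of Step~3 is locally
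minimal, because sufficiency is preserved under supersets. By
Lemma~\ref{lem:prune} again, it has at most $|J|\cdot\lceil r/d\rceil$ edges. The
procedure makes at most $2^d+|E|$ sufficiency tests. Taking
$d=\min\set{r,\lceil c\log r\rceil}$, we obtain the following theorem.

\begin{theorem}\label{thm:upper}
For every parity objective and every $c\ge1$, the ratio
$\lceil r/(c\log r)\rceil$ can be achieved with at most $2r^c+|E|$ sufficiency
tests. For B\"uchi and co-B\"uchi objectives this takes time
$r^c\cdot n^{O(1)}$. In particular, for these objectives the ratio $O(n/\log n)$
is achievable in polynomial time.
\end{theorem}

\section{Combining the Lower and Upper Bounds}
\label{sec:combining}

We first measure the ratio in the number of states.

\begin{theorem}\label{thm:main}
The following holds for synthesis games with $n$ states, one input signal, one
output signal, and a reachability objective.
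\begin{enumerate}
\item[(i)] For every $0<\eps<1/2$, it is NP-hard to distinguish
$\opt(G)\le n^\eps$ from $\opt(G)\ge n^{1-\eps}$. So unless
$\mathrm P=\mathrm{NP}$, no polynomial-time algorithm has ratio $n^{1-\eps}$ for
any $\eps>0$.
\item[(ii)] Unless
$\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{m^\delta})$, there is a
constant $c$ such that no polynomial-time algorithm has ratio
$n/2^{c(\log\log n)^2}$ for all large $n$.
\end{enumerate}
Both statements also hold for $\opt(C)$, where $C$ is a monotone circuit of size
$n$.
\end{theorem}
\begin{proof}
Let $f$ be a Boolean circuit of size $m$, where $m$ is large. Add unused inputs so
that it has exactly $m$ inputs and size at most $2m$. We apply
Theorem~\ref{thm:size} and then Theorem~\ref{thm:game}. Let $n$ be either $|C|$ or
the number of states of $G_C$. In both cases $2^\ell\le n\le8|C|$. Thus the
optimum is at most $\Delta$ if $f$ is satisfiable, and at least $n/\Delta$
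otherwise.

For~(i), choose an integer $a\ge1$ with $c_1\log(4a)\le\eps a$, and let
$\ell=a\lceil\log m\rceil$. The reduction takes polynomial time. Since
$\Lambda\le\log(4a)$, we have $\Delta\le m^{\eps a}\le n^\eps$, which proves the
first claim. An algorithm with ratio $n^{1-\eps}$ would solve the gap problem for
$\eps/3$.

For~(ii), let $0<\delta<1$ and $\ell=\lceil m^\delta\rceil$. Then
$\log m\le(\log\ell)/\delta$ and $\Lambda\le\log\ell\le\log\log n$, so
\[
\log\Delta\le(c_1/\delta)(\log\log n)^2 .
\]
Put $c=3c_1/\delta$. If $f$ is satisfiable, an algorithm with ratio
$n/2^{c(\log\log n)^2}$ returns a solution of size at most
$n/\Delta^2<n/\Delta$. A polynomial-time algorithm with this ratio therefore
decides satisfiability in time $2^{O(m^\delta)}$. If there is one for every $c$,
this holds for every $\delta$, and the inclusion follows from the NP-completeness
of circuit satisfiability.
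\qed
\end{proof}

The statement for circuits has consequences outside synthesis. For instance, the
reduction of Bazgan et al.~\cite{BCNS14} from monotone circuits to target set
selection preserves the optimum, so that problem is NP-hard to approximate within
some polynomial factor.

In terms of the number of cyclic states, we can say exactly when
Theorem~\ref{thm:upper} can be improved. Call circuit satisfiability
\emph{subexponential} if there is a constant $a$ such that, for every $\delta>0$,
some algorithm decides whether a Boolean circuit $f$ with $m$ inputs is
satisfiable in time $O(2^{\delta m}|f|^a)$. When the dependence on $\delta$ is
required to be effective, this is equivalent to
$\mathrm{FPT}=\mathrm{W[P]}$~\cite{ADF95,FG06}. The circuits here may be much
larger than $m$. In particular, we do not rely on the exponential-time hypothesis
for 3SAT, a refutation of which has been announced (see~\cite{LZ26}).

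\begin{theorem}\label{thm:threshold}
For each of the classes of reachability, B\"uchi, and co-B\"uchi objectives, the
following are equivalent.
\begin{enumerate}
\item[(i)] There is a constant $a$ such that, for every $c\ge1$, some algorithm
with running time $O(n^a)$ has ratio $\lceil r/(c\log r)\rceil$.
\item[(ii)] Circuit satisfiability is subexponential.
\end{enumerate}
In particular, unless circuit satisfiability is subexponential, no
polynomial-time algorithm has ratio $o(r/\log r)$.
\end{theorem}
\begin{proof}
Assume~(i), and fix $0<\delta<1$. Let $f$ have $m$ inputs. If $m$ is below a
constant that depends on $\delta$, we try all assignments. Otherwise we apply
Theorem~\ref{thm:gap} with $k=\lceil1/\delta\rceil$ and the extractor of
Theorem~\ref{thm:ext}(ii), and then Theorem~\ref{thm:game}. Each of $|\Gamma|$,
$D$, $N$, $K$, and $2^{m/k}$ is $O(2^{\delta m})$. So the game is built in time
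$O((2^{\delta m}|f|)^{a'})$, where $a'$ does not depend on $\delta$. It has
$r=2N+2\le4N$ and $\log r\ge\delta m/2$.

Run the algorithm for $c=\max\set{1,32kc_\delta/\delta}$. If $f$ is satisfiable,
the number of edges it returns is at most
\[
\Big(\frac{8N}{c\,\delta m}+1\Big)\,kc_\delta m\ \le\ \frac N4+kc_\delta m\ <\ \frac N2
\]
for large $m$. If $f$ is unsatisfiable, it returns at least $N/2$ edges. This
decides satisfiability in time $O((2^{\delta m}|f|)^{a''})$, where $a''$ does not
depend on $\delta$. Since $\delta$ was arbitrary, (ii) follows.

Assume~(ii), and fix $c\ge1$. We speed up Step~2 of the procedure in
Section~\ref{sec:upper}, with $d=\min\set{r,\lceil c\log r\rceil}$. Consider the
condition that $E_J$ is sufficient, that $|J|\le j$, and that $J$ agrees with given
choices on some of the groups. By Theorem~\ref{thm:fair}, it is computed by a
circuit with $d$ inputs that can be built in time $n^{O(1)}$, with an exponent
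independent of $c$. With $O(d)$ satisfiability tests on such circuits, we find
first the least feasible $j$ and then the set $J$, one group at a time. For
$\delta=1/c$ we have $2^{\delta d}\le2r$, so each test takes time $O(n^{a'})$ with
$a'$ independent of $c$. This proves~(i).

Finally, a polynomial-time algorithm with ratio $o(r/\log r)$ implies~(i). For
each $c$, it has the required ratio once $r$ exceeds a constant. For smaller $r$,
the procedure of Section~\ref{sec:upper} with $d=r$ finds a minimum set with
$O(|E|)$ sufficiency tests.
\qed
\end{proof}

Recall the example from the introduction, where the procedure of~\cite{CHJ08}
could lose a factor $r-1$. By Lemma~\ref{lem:prune} it never loses more than $r$,
and by Theorem~\ref{thm:threshold} an efficient replacement can gain only a
logarithmic factor in the worst case. One gap remains. The games in the proof of
Theorem~\ref{thm:threshold} have polynomially more states than cyclic states. As a
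function of $n$ alone, our bounds place the best ratio between
$n/2^{O((\log\log n)^2)}$ and $O(n/\log n)$, and we do not know where in this range
it lies.

\end{document}
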